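\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}_2}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Euler flows with bounded total vorticity]{Classical Euler flows with bounded total vorticity\\ can mix to all scales in bounded time}
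\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth solutions of the unforced two-dimensional Euler equations, with vorticity of $L^1$ norm at most one, can mix a passive scalar to an arbitrarily small scale, or dissipate it at an arbitrarily small diffusivity, in a time independent of the scale and of the diffusivity. In particular their flows are not compact in measure. Thus the compactness theory of Bouchut and Crippa does not extend to singular integrals of measures, even for classical Euler flows.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Compactness of flows and the Euler equations}

Which bounds on a divergence-free vector field $v$ confine its flow to a compact set for the convergence in measure? A Sobolev bound does, by DiPerna and Lions \cite{DL}, and so does a $BV$ bound, by Ambrosio \cite{A}. Building on the estimates of Crippa and De Lellis \cite{CDL}, Bouchut and Crippa \cite[Lemma 6.3]{BC} proved compactness when $\nabla v$ is a singular integral of a function $g$ that ranges in an \emph{equi-integrable} subset of $L^1$. The main example, developed in \cite{BBC}, is given by the two-dimensional Euler equations
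\begin{equation}\label{e:euler}
\partial_t v+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,
\end{equation}
for which $g$ is the vorticity $\curl v$.

The argument of \cite{BC} bounds the quantity $\int\log(1+|X-\bar X|/\delta)$, for two flows $X$ and $\bar X$, by a multiple of $\|g\|_{L^1}\log(1/\delta)$. This is of the same order as the trivial bound, and equi-integrability supplies the missing small factor. The case of measures, in which only $\|g\|_{L^1}$ is controlled, is left open in \cite[Section 1.4]{BC}. It is the case that arises when vortex sheets or point vortices are approximated by smooth data.

\subsection{The case when only the total vorticity is bounded}

We prove that compactness fails in this case, and that it fails among smooth solutions of \eqref{e:euler}. We work on $\T^2=\R^2/\Z^2$, with velocities of zero mean, and we recall that $\|\curl v(t)\|_{L^1}$ is constant in time for such solutions. For $\kappa\ge0$ let $\theta^\kappa$ solve
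\begin{equation}\label{e:scalar}
\partial_t\theta^\kappa+v\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa,\qquad \theta^\kappa(0)=f,
\end{equation}
and let $P_\eps=e^{\eps^2\Delta/4}$ be the Gaussian average at scale $\eps$.

\begin{theorem}[Mixing and dissipation in bounded time]\label{t:main}
There is an absolute constant $c>0$ such that the following holds for every $T>0$ and every $f\in L^2(\T^2)$ of zero mean.
\begin{itemize}
\item[(i)] For every $\eps>0$ there is a smooth solution $v$ of \eqref{e:euler} with $\|\curl v\|_{L^1}\le1$ such that
$$\|P_\eps\theta^0(T)\|_{L^2}\le 2e^{-cT}\|f\|_{L^2}.$$
\item[(ii)] For every $\kappa>0$ there is a smooth solution $v$ of \eqref{e:euler} with $\|\curl v\|_{L^1}\le1$ such that
$$\|\theta^\kappa(T)\|_{L^2}\le 2e^{-cT}\|f\|_{L^2}.$$
\end{itemize}
\end{theorem}

\begin{corol}[Loss of compactness]\label{c:main}
There are $T>0$ and smooth solutions $v_j$ of \eqref{e:euler} with $\|\curl v_j\|_{L^1}\le1$, converging in $C([0,T];L^p)$ for every $p<2$, whose flows at time $T$ have no subsequence converging in measure.
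\end{corol}

Consequently neither the compactness lemma nor the fundamental estimate \cite[Proposition 5.9]{BC} has a version with constants depending on $g$ only through its mass.

\subsection{Sketch of the proof}

We first build a vector field that does not solve \eqref{e:euler}. Its vorticity is carried by a moving curve, the boundary of a region $U$, and we impose that fluid crosses the curve at a rate proportional to the vorticity:
\begin{equation}\label{e:introflux}
\partial_t\ind_U+\div(\ind_U\nabla^\perp\psi)=D^{-1}\Delta\psi .
\end{equation}
Here $D$ is a large constant. For a given motion of the curve, \eqref{e:introflux} is a linear elliptic equation for $\psi$. We put small random waves on the curve at $n$ successive scales. The vorticity stays positive, so that its mass does not grow with $n$. By \eqref{e:introflux}, the flux through the curve does not decrease with $n$.

A particle that has crossed the curve then drifts away from it through all $n$ scales, in a bounded time. At each scale the Stokes drift of the waves stretches the distance to a neighbouring particle by much more than the ratio between consecutive scales. Hence a fixed fraction of very close pairs ends up far apart.

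This field solves \eqref{e:euler} up to a stress that is bounded in $L^1$ uniformly in $n$. We replace its vorticity by many weak point vortices, and we add one tight pair of opposite vortices. The pair moves very fast, and each weak vortex can deflect it by any angle. For suitable initial data it bounces among the weak vortices along a prescribed itinerary, and its impacts produce the required stress. Smoothing the vortices gives the classical solutions.

\subsection{Related results and possible extensions}

Nguyen \cite{N} extended \cite{BC} to measures that are derivatives of $BV$ functions. He also gave, for suitably chosen kernels and measures, a field with two regular Lagrangian flows. Bounded \emph{autonomous} planar fields with measure vorticity have the uniqueness property \cite{ABC}. Under a $BV$ bound mixing can be faster than exponential \cite{BRC}, but the time needed to reach scale $\eps$ diverges as $\eps\to0$, by \cite{A}. Dissipation at a rate independent of $\kappa$ is known for H\"older continuous fields \cite{DEIJ,AV}, including weak solutions of the three-dimensional Euler equations \cite{BSW}. These constructions give no bound on the total vorticity.

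The idea of generating a stress as the time average of one fast dipole is due to Bru\`e, Colombo and Kumar \cite{BCK}; see also \cite{DW,Li}. There it is iterated to produce weak solutions. Dorsz and Glass \cite{DG} steer point vortices by a further vortex whose motion is imposed, whereas our dipole moves freely. The three-vortex problem is classical \cite{Aref}, and the duality used in Section~\ref{s:euler} is that of Michell trusses \cite{BGS}. Large shears combined with small random kicks were used to obtain expansion in \cite{BXY}.

Our solutions depend on $f$, on $T$, and on $\eps$ or $\kappa$. They are bounded in $L^p$ for $p<2$, which is the setting of \cite{BC}, but their kinetic energy is not uniformly bounded, and one of their concentrated vortices has the sign opposite to the others. We do not settle whether compactness holds under the additional energy and sign conditions of Delort \cite{De}.

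\subsection{Plan of the paper}

Section~\ref{s:back} collects some tools. In Section~\ref{s:ell} we estimate the solutions of \eqref{e:introflux}, and in Section~\ref{s:sheet} we construct the curve. The separation of trajectories is proved in Section~\ref{s:sep}. Section~\ref{s:euler}, which is independent of the previous three, contains the approximation by Euler flows. The main results are deduced in Section~\ref{s:end}.

\subsection{About the constants}

We write $z=(x,y)=x+iy$, $z^\perp=iz$, $\nabla^\perp=(-\partial_y,\partial_x)$ and $\ee=(0,1)$. We fix $a=10^{-2}$, $\beta=10^{-3}$ and a sufficiently small $\eta$ with $1/\eta\in\mathbb N$, and we set
\begin{equation}\label{e:par}
\Lambda=\log\frac1\eta,\quad s=\eta^{100},\quad D=\eta^{-210},\quad R=s^{-10},\quad \lambda=R^{-20},\quad \tau_k=\lambda^k .
\end{equation}
In Sections~\ref{s:ell}--\ref{s:sep} the constants $C$, $c$ and those implied by $O(\cdot)$ are absolute; in particular they do not depend on $\eta$ or $k$. In those sections $o(1)$ refers to $\eta\to0$.

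\section{Background material}\label{s:back}

\subsection{Quasi-lines}

Let $\Sigma\subset\R^2$ be a properly embedded line such that
\begin{itemize}
\item[(A1)] the arc between any $p,q\in\Sigma$ has diameter at most $2|p-q|$.
\end{itemize}
Then both components of $\R^2\setminus\Sigma$ are uniform domains with absolute constants \cite{GH}. That is, any $p,q\in\Sigma$ are joined in either component by a path of length at most $C|p-q|$, along which the distance to $\Sigma$ is at least $c$ times the length to the nearer endpoint. In particular each component fills a fixed fraction of every ball centred on $\Sigma$.

If $p\in\Sigma$, $r\le r'$, and $h$ is continuous in $B(p,r')$ and harmonic off $\Sigma$, then Beurling's estimate \cite{GM} gives
\begin{equation}\label{e:beur}
\osc_{B(p,r)}h\le\osc_{\Sigma\cap B(p,r')}h+C(r/r')^{1/2}\osc_{B(p,r')}h .
\end{equation}
The same holds on each side of $\Sigma$ separately. Moreover, if $\Omega$ is a ball with $\Sigma$ removed and $\rho>0$, then
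\begin{equation}\label{e:green}
-\Delta P=\rho^{-2}\ind_{\{\dist(\cdot,\Sigma)\le10\rho\}}\ \text{ in }\Omega,\quad P|_{\partial\Omega}=0\qquad\Longrightarrow\qquad P\le C .
\end{equation}
Indeed the maximum of $P$ is attained within distance $10\rho$ of $\Sigma$, and Beurling's estimate in a ball of radius $C\rho$ around that point gives $\max P\le C+\frac12\max P$.

\subsection{Stability at a smooth vector field}

\begin{lemma}\label{l:stab}
Let $v_j$ and $b$ be smooth and divergence-free, with $v_j\to b$ in $L^1((0,T)\times\T^2)$. For $\kappa\ge0$ and $f\in L^2$, the corresponding solutions of \eqref{e:scalar} converge in $L^2$ at time $T$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth. If $\theta$ is the solution for $b$, the difference of the solutions solves the equation for $v_j$ with source $(b-v_j)\cdot\nabla\theta$. It therefore tends to zero in $L^1$, and it is bounded.
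\end{proof}

\subsection{Point vortices}

Let $K=\nabla^\perp\Delta^{-1}(\delta_0-1)$ on $\T^2$. This kernel is odd, and near the origin it is the sum of $K_0(z)=z^\perp/(2\pi|z|^2)$ and a smooth field. Convolution with $K$ is compact from measures to $L^p$ for $p<2$. The point vortex system with circulations $\gamma_i\ne0$ is
\begin{equation}\label{e:pv}
\dot z_i=\sum_{j\ne i}\gamma_jK(z_i-z_j).
\end{equation}
The next lemma is the periodic form of a theorem of Marchioro and Pulvirenti \cite{MP}. We include a short proof by the moment method of \cite{ISG}.

\begin{lemma}\label{l:mp}
Consider a solution of \eqref{e:pv} without collisions on $[0,T]$, and a smooth probability density $\varphi$ supported in $B(0,1)$. The solution of \eqref{e:euler} with initial vorticity $\sum_i\gamma_i\big(\eps^{-2}\varphi((\cdot-z_i(0))/\eps)-1\big)$ converges to $\sum_i\gamma_iK(\cdot-z_i(t))$ in $C([0,T];L^1)$ as $\eps\to0$.
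\end{lemma}

\begin{proof}
As long as each blob stays in a small fixed ball around $z_i(t)$, it moves in its own field, with kernel $K_0$, plus a uniformly Lipschitz field. Let $M_p$ be its $p$-th absolute moment about its centre of mass. We symmetrize the self-interaction and use
$$z\cdot K_0(z-z')=z'\cdot K_0(z-z'),\qquad |z\cdot K_0(z-z')|\le\min(|z|,|z'|)/|z-z'| .$$
This gives $\dot M_2\le CM_2$ and $\dot M_5\le CM_5+CM_1M_2$. Hence $M_1\le C\eps$ and $M_5\le C\eps^3$, and the centres solve \eqref{e:pv} up to $O(\eps)$.

Fix $\delta>0$. The part of the blob farther than $\delta$ from the centre has mass at most $C\eps^3\delta^{-5}$ and density at most $C\eps^{-2}$, so it induces a velocity at most $C_\delta\eps^{1/2}$. At distance $r\ge2\delta$ from the centre, the remaining part induces a radial velocity at most $CM_1/\delta^2$. The radius of the support thus satisfies $\dot r\le Cr+C_\delta\eps^{1/2}$ whenever $r\ge2\delta$. Taking $\delta$ and then $\eps$ small closes the continuity argument and proves the lemma.
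\end{proof}

\section{An elliptic estimate}\label{s:ell}

In this section and the next we work in the plane, and \emph{periodic} means of period one in $x$. Let $\Sigma$ be a smooth periodic embedded line, $U$ the region above it, and $\ell:\Sigma\to(0,1]$ a continuous periodic function. We write $\langle q\rangle_p=2+|q-p|/\ell(p)$.

\begin{definition}
The pair $(\Sigma,\ell)$ is \emph{admissible} if it satisfies (A1) and
\begin{itemize}
\item[(A2)] $\langle q\rangle_p^{-\beta}\le\ell(q)/\ell(p)\le\langle q\rangle_p^{\beta}$ for all $p,q\in\Sigma$;
\item[(A3)] the $i$-th arclength derivative of the curvature is bounded by $\sqrt s\,\ell^{-1-i}$, for $i=0,1,2$.
\end{itemize}
\end{definition}

Then $\Sigma$ is a single, almost flat graph in $B(p,100\ell(p))$. We denote by $\|F\|_{j,p}$ the sum of the $C^{j,1/2}$ norms of $F$ on the two sides of $\Sigma$ in $B(p,10\ell(p))$, with $\ell(p)$ taken as unit of length for the independent variable. The \emph{layer} is the union of the balls $B(p,5\ell(p))$, $p\in\Sigma$.

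Let $F$ be a periodic vector field, smooth up to $\Sigma$ from each side and vanishing outside the layer. By the Lax--Milgram theorem the equation
\begin{equation}\label{e:hall}
\div(\nabla w-D\ind_U\nabla^\perp w)=\div F
\end{equation}
has a unique periodic solution with finite energy per period that tends to zero as $y\to+\infty$. This is an elliptic transmission problem, so $w$ is bounded, continuous and smooth up to $\Sigma$ from each side, and it depends smoothly on parameters.

\begin{propos}\label{p:ell}
Let $(\Sigma,\ell)$ be admissible, $j\in\{1,2\}$ and $p\in\Sigma$. Assume that $\ell(q)\|F\|_{j,q}\le M\langle q\rangle_p^{a/2}$ for all $q\in\Sigma$. Then
\begin{equation}\label{e:ell}
\ell(p)\|\nabla w\|_{j,p}\le CM,\qquad \osc_{B(p,r)}w\le CM\big(r/\ell(p)\big)^{2a}\quad\text{for }r\ge\ell(p).
\end{equation}
The trace of $w$ on $\Sigma$ satisfies the same bounds, for tangential derivatives, with $M/D$ in place of $M$.
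\end{propos}

\begin{proof}
We may assume $F\not\equiv0$. Set $f(q)=\ell(q)\|F\|_{j,q}$ and
$$m(p,r)=\sup_{q\in\Sigma}f(q)\big(r/\ell(q)\big)^a\big(1+|p-q|/r\big)^{-a}.$$
For all $p,p'\in\Sigma$, $A\ge1$ and $\rho,|p-p'|\le r$ we have
\begin{equation}\label{e:gauge}
f(p)\le m(p,\ell(p)),\quad m(p,Ar)\le A^{2a}m(p,r),\quad m(p',\rho)\le2(\rho/r)^am(p,r).
\end{equation}
At the point $p$ of the statement, (A2) gives $m(p,r)\le CM(r/\ell(p))^{2a}$ for $r\ge\ell(p)$. It is therefore enough to prove the bounds at every point of $\Sigma$, with $m$ on the right-hand side.

Let $N$ be the least constant such that $\osc_{B(p,r)}w\le Nm(p,r)$ for all $p\in\Sigma$ and $r\ge\ell(p)$. Let $N'$ be the least constant in the corresponding two bounds for the trace. Both are finite, because $m$ is bounded below.

\medskip
{\sc Step 1. The trace controls the solution.} In $\Omega=B(p,Ar)\setminus\Sigma$ we have $\Delta w=\div F$. Write $w=h+P$, with $h$ harmonic and $P=0$ on $\partial\Omega$. If $B(q,5\ell(q))$ meets $\Omega$, then $\ell(q)+|q-p|\le CAr$ by (A2), and in this ball
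$$|\div F|\le Cf(q)\ell(q)^{-2}\le C\big(\ell(q)/Ar\big)^a\,m(p,Ar)\,\ell(q)^{-2}.$$
We group the balls according to the dyadic size of $\ell(q)$ and apply \eqref{e:green} to each group. This gives $|P|\le Cm(p,Ar)$. By \eqref{e:beur},
$$N\le C_A(1+N')+CA^{2a-1/2}N,$$
and choosing $A$ large we obtain $N\le C(1+N')$. Schauder estimates now give
\begin{equation}\label{e:sch}
\ell(p)\|\nabla w\|_{j,p}\le C(1+N')\,m(p,\ell(p)),\qquad |\nabla w-F|(z)\le C(1+N')\frac{m(p,d)}{d}.
\end{equation}
In the second bound $p$ is a point of $\Sigma$ nearest to $z$, and $d=\max(|z-p|,\ell(p))$.

\medskip
{\sc Step 2. The solution controls the trace.} On the two sides of $\Sigma$ we can write $\nabla w-F=\nabla^\perp g^\pm$. Equation \eqref{e:hall} says that $Dw-g^++g^-$ is constant on $\Sigma$. We integrate \eqref{e:sch} along the paths given by the uniformity of the two sides. The integrals converge geometrically at both ends by \eqref{e:gauge}, so that
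$$\osc_{\Sigma\cap B(p,r)}g^\pm\le C(1+N')\,m(p,r).$$
The derivatives of $g^\pm$ are bounded directly by \eqref{e:sch}. Hence $N'\le C(1+N')/D$. Since $D$ is large, $N'\le C/D$ and $N\le C$.
\end{proof}

\section{A permeable vortex sheet}\label{s:sheet}

\subsection{The inductive hypotheses}

Let $\Sigma_0=\{y=0\}$ and $\psi_0=x/D+\max(-y,0)$. For $t\in[0,1]$ we construct smoothly moving periodic curves $\Sigma_k(t)$, with upper regions $U_k(t)$, and continuous functions $\psi_k$, smooth up to $\Sigma_k$ from each side. The difference $\psi_k-\psi_0$ will be periodic and bounded, and $u_k=\nabla^\perp\psi_k$ will satisfy
\begin{equation}\label{e:flux}
\partial_t\ind_{U_k}+\div(\ind_{U_k}u_k)=D^{-1}\Delta\psi_k .
\end{equation}
Then $\Delta\psi_k$ is a measure on $\Sigma_k$, of mass one per period. Call $\gamma_k$ its density, $\nu$ the unit normal pointing into $U_k$, and $u_k^+$, $u_k^-$ the velocity above and below the curve. We have $u_k^+-u_k^-=\gamma_k\nu^\perp$ on $\Sigma_k$, and by \eqref{e:flux} the normal velocity of $\Sigma_k$ is the normal component of
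$$V_k=u_k^+-D^{-1}\gamma_k\nu .$$
We set $\ell_k=\tau_k\gamma_k$ and require, for all times and all $p,q\in\Sigma_k$:
\begin{itemize}
\item[(I1)] $2^{-k}\le\gamma_k\le2^k$, $|V_k|\le2^k$, and $(\Sigma_k,\ell_k)$ is admissible;
\item[(I2)] $|V_k(q)-V_k(p)|\le\gamma_k(p)\langle q\rangle_p^\beta$;
\item[(I3)] $\tau_k\|\nabla u_k\|_{1,p}\le\sqrt s$ and $\tau_k\|(\partial_t+V_k(p)\cdot\nabla)u_k\|_{1,p}\le\gamma_k(p)$.
\end{itemize}
These hold for $k=0$. Assume that they hold up to $k-1$.

The \emph{frame of order $k$} at a point $p\in\Sigma_{k-1}(t_0)$ is the following Galilean frame. Its origin is at $p$ at time $t_0$ and moves with the constant velocity $V_{k-1}(t_0,p)$. Its $y$-axis is along $\nu$. Time is counted from $t_0$ in units of $\tau_k$, and the unit of length is $\tau_k\gamma_{k-1}(t_0,p)$. Equation \eqref{e:flux} keeps its form in such a frame.

\begin{lemma}\label{l:frame}
Let $1\le N\le(\lambda\sqrt R)^{-1}$. In a frame of order $k$, for $|t|,|z|\le N$, the curve $\Sigma_{k-1}$ is a graph of height $O(N^2\lambda)$ and slope $O(N\lambda)$, and
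$$u^\pm_{k-1}=u_0^\pm+O(N\lambda),\qquad \gamma_{k-1}=1+O(N\lambda),\qquad V_{k-1}=O(N\lambda).$$
The curvature, $\nabla u_{k-1}$, $\partial_tu_{k-1}$, and their derivatives controlled by {\rm(A3)} and {\rm(I3)}, are $O(\lambda)$.
\end{lemma}

\begin{proof}
The solution of $\dot p=V_{k-1}(t,p)$ stays on the curve, and by (I3) the traces $u_{k-1}^\pm$ vary along it at rate $O(\lambda)$. These traces determine $\gamma_{k-1}$, $\nu$ and $V_{k-1}$. The spatial bounds in (A3) and (I3), applied at $p(t)$, give the rest.
\end{proof}

\subsection{Adding waves}

Fix a smooth $1$-periodic function $\Upsilon:\R\to\mathbb C$ that vanishes near the integers and satisfies $\int_0^1\Re\Upsilon\;d\Im\Upsilon=-1$. Let $0\le A(x)\le1$ be a cutoff with derivatives $O(R^{-2})$, equal to $1$ for $|x|\le R^4/2-2R^2$ and to $0$ for $|x|\ge R^4/2-R^2$. Let $\chi(y)$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

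Divide $[0,1]$ into \emph{cycles} of length $D\tau_k$. At the beginning of a cycle, measure arclength on $\Sigma_{k-1}$ in the local unit $\tau_k\gamma_{k-1}$; one period then has length at least $c/\lambda$. Choose a periodic family of equally spaced points, with spacing in $[R^4,R^4+1]$ and a uniformly random offset. Choose also a uniformly random angle $\vartheta$. All these choices, for all cycles and all $k$, are independent. In the frame of order $k$ at each chosen point set
\begin{equation}\label{e:wave}
G(t,x)=sA(x)\Re\big(\Upsilon(t)\Phi(x)\big),\qquad
\Phi'(z)=\begin{cases}e^{iz}+e^{2iz+i\vartheta},&0\le t<\eta s^{-2},\\ e^{25iz},&\eta s^{-2}\le t\le D,\end{cases}
\end{equation}
with $\Phi\to0$ as $y\to+\infty$. We call the two parts of the cycle the \emph{kick} and the \emph{shear}.

For fixed $t$, let $Y_t$ be the time-one map of the Hamiltonian $G(t,x)\chi(y)$. It preserves area, and $\partial_tY_t=(\nabla^\perp J)\circ Y_t$ for a function $J$. Both $Y_t-\mathrm{id}$ and $J$ are supported in the rectangle $\operatorname{spt}A\times[-2,2]$, and they are $O(s)$ together with their derivatives. For $|y|\le1/4$,
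\begin{equation}\label{e:Y}
Y_t(x,y)=(x,y+G_x),\qquad J=G_t .
\end{equation}
By Lemma~\ref{l:frame} and (A1) the rectangles are disjoint, with gaps of order $R^2$. So we obtain a single periodic diffeomorphism $Y=Y_t$ of the plane, which is the identity near the ends of each cycle. We define $\Sigma_k=Y(\Sigma_{k-1})$.

In each rectangle, with stream functions taken in its frame, set
$$\tilde\psi=\psi_{k-1}\circ Y^{-1}+J,\qquad F=\big((\nabla Y\,\nabla Y^T)\circ Y^{-1}-I\big)\nabla(\psi_{k-1}\circ Y^{-1})-\nabla J .$$
Elsewhere set $\tilde\psi=\psi_{k-1}$ and $F=0$. Pushing \eqref{e:flux} forward by $Y$ gives
$$\partial_t\ind_{U_k}+\div(\ind_{U_k}\nabla^\perp\tilde\psi)=D^{-1}(\Delta\psi_{k-1})\circ Y^{-1}=D^{-1}(\Delta\tilde\psi+\div F).$$
Hence $\psi_k=\tilde\psi+w$ satisfies \eqref{e:flux}, where $w$ solves \eqref{e:hall} with $U=U_k$. Note that the construction up to time $t$ involves only the random choices made before $t$.

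\begin{propos}\label{p:ind}
For every value of the random choices, {\rm(I1)--(I3)} hold at order $k$. For $p\in\Sigma_k$ the function $w$ satisfies the conclusions of Proposition~\ref{p:ell} with $j=2$ and $M=Cs\gamma_k(p)\ell_k(p)$. The increment $\phi_k=\psi_k-\psi_{k-1}$ satisfies
\begin{gather}
\osc_{B(p,r)}\phi_k\le Cs\gamma_k(p)\ell_k(p)\big(r/\ell_k(p)\big)^{2a}\qquad\text{for }r\ge\ell_k(p),\label{e:osc}\\
|\phi_k|\le\tau_k^{0.95},\qquad|\nabla_{t,z}\phi_k|\le\tau_k^{-0.05}.\label{e:sup}
\end{gather}
\end{propos}

\begin{proof}
{\sc Step 1. Geometry.} Let $\gamma$ be any continuous periodic function on $\Sigma_k$ with $\gamma\circ Y=(1+O(s))\gamma_{k-1}$. We claim that $(\Sigma_k,\tau_k\gamma)$ is admissible. Condition (A3) follows from \eqref{e:Y} and Lemma~\ref{l:frame}.

For (A2), take $p,q\in\Sigma_{k-1}$. If $|p-q|\le\ell_{k-1}(p)$, then (I3) shows that the ratio of the values of $\gamma$ at their images is $1+O(\sqrt s)$. Otherwise, passing to the images changes the ratio by a factor $1+O(s)$, while it multiplies $\langle q\rangle_p$ by at least $c/\lambda$.

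For (A1), take an arc of $\Sigma_k$ and its successive preimages $S_j\subset\Sigma_j$. Let $j$ be the first index for which $S_j$ is longer than $\max_{S_j}\ell_j$, or $j=k$ if there is none below $k$. The length of $S_j$ is $1+O(\sqrt s)$ times its chord. This is trivial if $j=0$, and otherwise it follows from (A2) and (A3) for $S_{j-1}$ and from $\nabla Y=I+O(s)$. The later maps, if any, move the points of $S_j$ by at most $C\lambda\max_{S_j}\ell_j$. This proves the claim.

\medskip
{\sc Step 2. Spatial estimates.} In the local frames $\|F\|_{2,q}\le Cs$. By (A2) we can apply Proposition~\ref{p:ell} at every $p$, with $\gamma=\gamma_{k-1}\circ Y^{-1}$, $\ell=\tau_k\gamma$ and $M=Cs\gamma(p)\ell(p)$. Thus, in a frame of order $k$ and near its origin, $u_k^\pm=u_0^\pm+O(s)$ in $C^{2,1/2}$. In particular
\begin{equation}\label{e:ratio}
\gamma_k\circ Y=(1+O(s))\gamma_{k-1},\qquad V_k\circ Y=V_{k-1}+O(s)\gamma_{k-1}.
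\end{equation}
Step 1 now gives (I1), and the argument used for (A2) gives (I2). Applying Proposition~\ref{p:ell} again with $\ell=\ell_k$, we obtain the assertion about $w$, the first part of (I3), and \eqref{e:osc}.

\medskip
{\sc Step 3. The time derivative.} Fix a time and a point $p\in\Sigma_k$. By (I2) and Step 2, the field $V_k-V_k(p)$ has a smooth periodic extension $V'$, supported in the layer, with $\|V'\|_{2,q}\le C\gamma_k(p)\langle q\rangle_p^\beta$. Set $V=V_k(p)+V'$ and $\mathcal D=\partial_t+V\cdot\nabla$. This derivative is tangent to the moving curve, so $\mathcal Dw$ is continuous.

We differentiate in time the weak form of \eqref{e:hall},
$$\int(\nabla w-F)\cdot\nabla\varphi=D\int_{U_k}\nabla^\perp w\cdot\nabla\varphi,$$
with test functions satisfying $\mathcal D\varphi=0$. The right-hand side is invariant under changes of variables that preserve orientation. Therefore $\mathcal Dw$ solves \eqref{e:hall} with $F$ replaced by
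$$\dot F=\mathcal DF+\nabla V^T\nabla w+(\nabla V-\div V\,I)(\nabla w-F).$$
This field vanishes outside the layer. In the frame of a rectangle $\partial_tF=O(s)$ in $C^{1,1/2}$, by Lemma~\ref{l:frame}. Together with Step 2 this gives
$$\ell_k(q)\|\dot F\|_{1,q}\le Cs\,\gamma_k(p)^2\langle q\rangle_p^{2\beta}.$$
Proposition~\ref{p:ell} with $j=1$ yields $\tau_k\|\nabla\mathcal Dw\|_{1,p}\le Cs\gamma_k(p)$. The same bound holds for $\nabla(V'\cdot\nabla w)$ by Step 2, and for $(\partial_t+V_k(p)\cdot\nabla)\nabla\tilde\psi$ by Lemma~\ref{l:frame}. This proves the second part of (I3).

Finally, $w$ and $\mathcal Dw$ are bounded, harmonic outside the layer, and tend to zero as $y\to+\infty$. Taking $r=3$ in \eqref{e:ell} and using the maximum principle, we get $|w|\le C^k\tau_k^{1-2a}$ and $|\mathcal Dw|+|\nabla w|\le C^k\tau_k^{-2a}$. The explicit term $\tilde\psi-\psi_{k-1}$ obeys the same bounds, and \eqref{e:sup} follows.
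\end{proof}

\subsection{The vector field on the torus}

To obtain a bound on the time derivative that is uniform in the number of steps, we cut off the increments. Let $\delta_k=\tau_k^{1/3}$. A mollification of $\ind_{U_k}$ at scale $\delta_k$ takes values in $[c,1-c]$ within distance $c\delta_k$ of $\Sigma_k$. Composing it with a fixed function, we get a smooth $\chi_k$ that equals $1$ there and vanishes at distance greater than $\delta_k$. The length of $\Sigma_k$ per period and its speed are at most $2^k$. Hence $\operatorname{spt}\chi_k$ has area at most $C2^k\delta_k$ per period, and $|\partial_t\chi_k|\le C4^k\delta_k^{-2}$. By \eqref{e:sup},
\begin{equation}\label{e:time}
\|\nabla_{t,z}(\chi_k\phi_k)(t)\|_{L^2}\le\tau_k^{1/10}.
\end{equation}
Fix a field $\bar u=(\bar u_1(y),1/D)$ on $\T^2$ that equals $u_0$ for $|y|\le1/4$ and is smooth for $y\ne0$. For $n\ge1$ define on $\T^2$
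\begin{equation}\label{e:bn}
b_n=\bar u+\nabla^\perp\sum_{k=1}^n\chi_k\phi_k .
\end{equation}
For $|y|\le1/4$ we have $b_n=u_n-\nabla^\perp\varrho$, where $\varrho=\sum_{k\le n}(1-\chi_k)\phi_k$. The function $\phi_k$ is harmonic off $\Sigma_{k-1}\cup\Sigma_k$, and all the curves $\Sigma_j$ with $j\ge k-1$ lie within distance $\tau_k^{0.95}$ of $\Sigma_k$. So \eqref{e:sup} gives
\begin{equation}\label{e:rho}
|\nabla^2\varrho|\le C\sum_k\tau_k^{0.95}\delta_k^{-2}\le1,\qquad\nabla\varrho=0\ \text{ on }\Sigma_n,\qquad \curl b_n\ge-C .
\end{equation}

\section{Separation of trajectories: the main estimate}\label{s:sep}

Throughout this section $b(t)=b_n(t)*m_t$, where the $m_t$ are deterministic smooth probability densities, continuous in $t$ and supported in $B(0,\tau_n^3)$. We denote by $X$ the flow of $b$.

For $0\le k\le n$ we say that a point $z\in U_k(t)$ is \emph{at level $k$} at time $t$ if its nearest point $p\in\Sigma_k(t)$ satisfies $\ell_k(p)/R\le|z-p|\le\ell_k(p)$. In the next two lemmas we fix such a point, with $k\ge1$ and $t\le3/4$, and we use the frame of order $k$ at $Y^{-1}(p)$. We write
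$$T_*=2D/(\lambda R),\qquad d=\dist(z,\Sigma_k).$$
By Lemma~\ref{l:frame} and \eqref{e:ratio}, $\gamma_k$ and $\ell_k$ equal $1+O(s)$ for $|t|,|z|\le 2T_*$.

Given $\alpha\in[0,1]$, let $\mathcal G(t,z)=s\alpha\Re(\Upsilon(t)\Phi(z))$, with $\Phi$ as in \eqref{e:wave}. Let $Q$ be the harmonic extension, bounded in $y>0$, of the trigonometric polynomial $-\mathcal G_x\mathcal G_{ty}(t,x,0)$. Our model for the stream function is
$$\Psi=x/D+\mathcal G_t+Q .$$

\begin{lemma}[The velocity above the sheet]\label{l:vel}
Let $0\le t\le T_*$, $z\in U_k$, $|z|\le T_*$ and $1/(2R)\le d\le3/(\lambda R)$.
\begin{itemize}
\item[(i)] If $d\le1/R$, then $d$ is increasing along the trajectory through $(t,z)$.
\item[(ii)] If $d\ge R/8$, then $b=\ee/D+O(s^{5/2})$ and $|\nabla b|\le Cs^{5/2}d^{-3/2}+C\lambda$.
\item[(iii)] If $d\le R/4$ and $t,|z|\le R^2$, then
$$b=\nabla^\perp\Psi+O(s^{5/2}),\qquad\nabla b=\nabla\nabla^\perp\Psi+O\big(s^{5/2}(1+d)^{-3/2}\big).$$
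In $\Psi$, time is counted from the beginning of the current cycle, $x$ is counted from the centre of the nearest rectangle, and $\alpha$ is the value of $A$ at any abscissa within bounded distance of $x$.
\end{itemize}
\end{lemma}

\begin{proof}
In our units $m_t$ is supported in $B(0,\lambda)$, so it suffices to estimate $b_n$ in a slightly larger region. By \eqref{e:osc}, \eqref{e:ratio} and interior estimates, $|\nabla^i\phi_j|\le\lambda^{0.9(j-k)}d^{2a-i}$ for $j>k$ and $i=1,2$. With \eqref{e:rho} this gives
$$|b_n-u_k|\le C/R,\qquad|\nabla(b_n-u_k)|\le\lambda^{1/2}(1+d)^{-3/2}+C\lambda .$$
For $d\le1/R$, the definition of $V_k$ and (I3) then give $\dot d=\gamma_k/D+O(1/R)>0$, which is (i). For $d\ge R/8$ we have $|\nabla^i\phi_k|\le Csd^{2a-i}$, while $u_{k-1}=\ee/D+O(D/R)$ and $\nabla u_{k-1}=O(\lambda)$ by Lemma~\ref{l:frame}. This proves (ii).

For (iii), let $B$ be the ball of radius $R$ centred at the point of $\Sigma_k$ below $z$. It meets at most one rectangle. By Lemma~\ref{l:frame} with $N=R^5$, the frame of that rectangle differs from ours by a translation in $t$ and $x$, up to errors $O(\lambda^{1/2})$. Replacing $A$ by $\alpha$ in $B$ costs $O(s/R)$. The trace of $w$ has oscillation at most $CsR^{2a}/D\le s^{5/2}$ in $B$. Thus by \eqref{e:Y}, in $B$ and up to an additive constant,
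$$\Sigma_k=\{y=\mathcal G_x(t,x,0)+O(s^{5/2})\},\qquad\psi_k|_{\Sigma_k}=x/D+\mathcal G_t(t,x,0)+O(s^{5/2}),$$
with errors measured in $C^{2,1/2}$. By the choice of $Q$, the trace of $\Psi$ has the same expansion.

The function $\psi_k-\Psi$ is harmonic in $U_k\cap B$, where its oscillation is at most $CsR^{2a}$ by \eqref{e:osc}. By \eqref{e:beur}, its oscillation in the concentric ball of radius $r\ge1$ is at most
$$Cs^{5/2}+CsR^{2a-1/2}r^{1/2}\le Cs^{5/2}r^{1/2}.$$
Interior and boundary Schauder estimates give (iii).
\end{proof}

\begin{lemma}[Passage through one level]\label{l:pass}
The trajectory through the given point is at level $k-1$ at time $T_*$. It satisfies $d\ge1/(2R)$ on $[0,T_*]$ and $d\ge2$ on $[4D,T_*]$. Let $r(t)$ be its distance from a second trajectory.
\begin{itemize}
\item[(i)] On any subinterval of $[0,T_*]$ on which $r\le\lambda$, $\log r$ varies by at most $C\Lambda^2$.
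\item[(ii)] Conditionally on the random choices made before the initial time, with probability at least $1-\eta^{1/5}$, either $r$ exceeds $\lambda$ at some time in $[0,T_*]$ or $r(T_*)\ge e^{\Lambda^2/6}r(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound $d\ge1/(2R)$ follows from Lemma~\ref{l:vel}(i), as long as the trajectory stays in the range of that lemma. Step 2 shows that it does.

\medskip
{\sc Step 1. The Stokes drift.} We expand the flow of $\nabla^\perp\Psi$ over one period of $\Upsilon$. The first-order displacement is $\xi=\nabla^\perp\mathcal G$, and it vanishes at the end of the period. The second-order displacement is $\int_0^1(\xi\cdot\nabla\xi_t+\nabla^\perp Q)\,dt$. Integrating by parts in time,
$$\int_0^1\xi\cdot\nabla\xi_t\,dt=\frac12\nabla^\perp\!\int_0^1(\mathcal G_x\mathcal G_{ty}-\mathcal G_y\mathcal G_{tx})\,dt=\nabla^\perp\!\int_0^1\mathcal G_x\mathcal G_{ty}\,dt .$$
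The last integral equals $s^2\alpha^2|\Phi'|^2$, by the normalization of $\Upsilon$. So the second-order displacement is $\nabla^\perp H$, where $H$ is $s^2\alpha^2|\Phi'|^2$ minus the harmonic extension of its values on $y=0$. With $g(y)=e^{-y}-e^{-3y}$,
$$H=s^2\alpha^2\begin{cases}e^{-2y}+e^{-4y}-2-2g(y)\cos(x+\vartheta)&\text{during the kick,}\\ e^{-50y}-1&\text{during the shear.}\end{cases}$$
In the range of Lemma~\ref{l:vel}(iii), one period therefore displaces the particle by $\ee/D+\nabla^\perp H+O(s^{5/2})$. If $r\le\lambda$, it multiplies the difference of the two trajectories by a matrix
\begin{equation}\label{e:period}
I+\nabla\nabla^\perp H+O\big(s^{5/2}(1+y)^{-3/2}\big).
\end{equation}
Within a period, displacement and distortion are $O(s)$.

\medskip
{\sc Step 2. The ascent.} Note that $s^2D=\eta^{-10}$ and $s^{5/2}D=\eta^{40}$. Each cycle raises the particle by $1+O(\eta)$ and moves it horizontally by $O(\eta^{-10})$. It thus reaches $d=R/4$ before time $RD\le R^2$, with $|z|\le R^2$. From then on Lemma~\ref{l:vel}(ii) applies, and $y=(1+o(1))t/D$ and $|x|\le t$. By Lemma~\ref{l:frame}, the curves $\Sigma_{k-1}$ and $\Sigma_k$ have height $O(s+t^2\lambda)=o(y)$ nearby. At time $T_*$ the distance from $\Sigma_{k-1}$ is $(2+o(1))/(\lambda R)$, while $\ell_{k-1}=(1+o(1))/\lambda$. The particle is then at level $k-1$. In this second stage $\int|\nabla b|\,dt\le1$.

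\medskip
{\sc Step 3. The effect of a cycle.} Consider a cycle of the first stage that starts at height $y$, and multiply the matrices \eqref{e:period}. The kick gives $I+O(\eta(1+y)^{-3/2})$. The shear gives
$$\begin{pmatrix}1&\sigma\\0&1\end{pmatrix}+O\big(\eta^{20}(1+y)^{-3/2}\big),\qquad|\sigma|\le C\eta^{-10}e^{-50y},$$
because the errors add up to $O(\eta^{40}(1+y)^{-3/2})$ and are amplified by at most $C(1+|\sigma|)^2$. If $\alpha=1$ throughout the cycle, then also $|\sigma|\ge c\eta^{-10}e^{-50y}$. The upper bounds hold for parts of cycles too. Hence all the cycles with $y\ge\Lambda/5$ together change $r$ by a bounded factor, and each of the $O(\Lambda)$ other cycles changes $\log r$ by $O(\Lambda)$. This proves (i).

\medskip
{\sc Step 4. Expansion.} Consider a complete cycle with $1\le y\le\Lambda/5$, and condition on the past. With probability $1-O(R^{-2})$ the offset is such that $\alpha=1$ during the whole cycle. Normalize the difference of the trajectories at the beginning of the cycle to a unit vector $(h_1,h_2)$. After the kick its second component is
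$$h_2+2\eta\big(g(y)h_1\cos(x+\vartheta)+g'(y)h_2\sin(x+\vartheta)\big)+O(\eta^2).$$
Here $g(y)\ge\eta^{1/4}$. Either $|h_2|\ge1/2$, or the sinusoid in $\vartheta$ has amplitude at least $\eta^{5/4}$. In both cases this component has modulus at least $\eta^{7/4}$, except with probability $C\eta^{1/4}$.

Suppose this happens. If $|\sigma|\eta^{7/4}\ge4$, the first component after the shear has modulus at least $c|\sigma|\eta^{7/4}$. Otherwise the second one has modulus at least $c|\sigma|\eta^{7/2}$. In both cases the cycle increases $\log r$ by at least $6\Lambda-50y$. With probability at least $1-C\Lambda\eta^{1/4}$ this occurs in all these cycles. By Step 3 the total increase of $\log r$ is then at least
$$\int_0^{\Lambda/5}(6\Lambda-50y)\,dy-C\Lambda=\frac{\Lambda^2}5-C\Lambda\ge\frac{\Lambda^2}6 .\qedhere$$
\end{proof}

\begin{propos}[Fundamental estimate]\label{p:sep}
There is $c_0>0$, depending only on $\eta$, with the following property. Let $\tau_{n+1}^8<\eps\le\tau_n^8$. Let $z$ be uniform on $\T^2$ and $\xi$ a standard Gaussian vector, independent of each other and of $b$. Then
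$$\mathbb P\Big(\dist\big(X(1,z),X(1,z+\eps\xi)\big)\ge c_0\Big)\ge c_0 .$$
\end{propos}

\begin{proof}
{\sc Step 1. From level $n$ to level $0$.} Call $(t,z,\xi)$ \emph{good} if $t\le1/2$, the point $X(t,z)$ is at level $n$, and the two trajectories are at distance at least $\eps\tau_n$ at time $t$. This is decided by the choices made before $t$, on which we condition.

By Lemma~\ref{l:pass} the first particle then reaches the levels $n-1,\dots,0$ at deterministic times, within a total time $T_*\sum_{k\ge1}\tau_k<1/4$. Let $r_k$ be the distance between the particles when level $k$ is reached, in the units of the corresponding frame (the original units if $k=0$). Set $W_k=\log^+(\lambda/r_k)$. A change of units costs $O(\Lambda)$. Hence, for an absolute constant $C_1$, we always have $W_{k-1}\le W_k+C_1\Lambda^2$. Moreover, if $W_k\ge C_1\Lambda^2$ then the distance stays below $\lambda$ during the passage, so that $W_{k-1}\le W_k-\Lambda^2/7$ with conditional probability at least $1-\eta^{1/5}$. For small $\eta$ it follows that
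$$\E\,e^{W_{k-1}/\Lambda^2}\le0.9\,\E\,e^{W_k/\Lambda^2}+e^{2C_1}.$$
Since $W_n\le Cn\Lambda$, we obtain $\E\,e^{W_0/\Lambda^2}\le C$. Thus $r_0\ge e^{-C\Lambda^2}$ with probability at least $1/2$.

At that time the first particle has height $(2+o(1))/R$. Until time $1$ it remains in the strip $1/R\le y\le1/5$, where $b=\ee/D$. So the distance at time $1$ is still at least $e^{-C\Lambda^2}$.

\medskip
{\sc Step 2. Counting the particles.} At every time the points at level $n$ fill an area at least $\frac12\int_{\Sigma_n}\ell_n=\tau_n/2$. The law of the pair has density at most $C\eps^{-2}$ on $\T^2\times\T^2$, and this bound is preserved by the flow. So the probability that the distance is less than $\eps\tau_n$ at a given time is at most $C\tau_n^2$. For every realization of $b$, the good triples therefore have measure at least $\tau_n/8$.

On the other hand, the good times of a given $(z,\xi)$ lie in an interval of length $4D\tau_n$. Indeed, after that delay the particle has $d\ge2$ for the rest of the passage through level $n$. During a later passage $k<n$ it stays at distance $1/(2R)$ from $\Sigma_k$, in the units of that passage, whereas the points at level $n$ are within distance $C\lambda$. Integrating Step 1 over the good triples, we find that the final distance exceeds $e^{-C\Lambda^2}$ with probability at least $c/D$.
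\end{proof}

\section{Approximation by classical Euler flows}\label{s:euler}

\begin{theorem}\label{t:approx}
Let $M,\Gamma>0$. Let $b$ be a smooth divergence-free field of zero mean on $[0,T]\times\T^2$, with $b(0)=0$ and $\curl b>-M$. Assume that
\begin{equation}\label{e:reyn}
\partial_tb+\div(b\otimes b+\sigma)+\nabla p=0,
\end{equation}
where $\sigma$ is smooth, symmetric and nonnegative, and $\int\tr\sigma(t)<\Gamma^2/(2\pi)$ for all $t$. Then $b$ is a limit in $C([0,T];L^1)$ of smooth solutions of \eqref{e:euler} with $\|\curl v\|_{L^1}\le2M+2\Gamma$.
\end{theorem}

\subsection{Scattering of a dipole}

Consider in the plane two vortices $z_\pm$ with circulations $\pm\Gamma$, and a vortex $z_0$ with circulation $\gamma>0$. Set
$$w=z_+-z_-,\qquad m=(z_++z_-)/2,\qquad\zeta=(z_0-m)/w .$$
An isolated dipole has velocity $-i\Gamma w/(2\pi|w|^2)$, so $z_0$ lies ahead of it when $\Im\zeta<0$. The impulse $\Gamma w+\gamma z_0$ is conserved.

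\begin{lemma}\label{l:scat}
There is a continuous family of collision-free motions, indexed by a compact interval of asymptotic values of $\Re\zeta$, along which $\Re\zeta$ is bounded and $\Im\zeta$ goes from $-\infty$ to $+\infty$, and such that the total change of $\arg w$ covers an interval of length $10\pi$.
\end{lemma}

\begin{proof}
We may take $\Gamma=1$. Let $q=(\zeta^2-1/4)^{-1}$, and let a prime denote $2\pi|w|^2\,d/dt$. The equations of motion give
$$\bar\zeta'=-i\big(1+(1+2\gamma\Re\zeta)q\big),\qquad(\log\bar w)'=i\gamma q .$$
The first equation has the integral
$$I=(1+2\gamma\Re\zeta)\left|\frac{\zeta-1/2}{\zeta+1/2}\right|^{2\gamma}.$$
In $\Re\zeta\ge0$ the only critical points of $I$, and the only equilibria, are $\pm i\sqrt3/2$; there $q=-1$. For $1<I_0\le2$ the set $\{I=I_0,\ \Re\zeta\ge0\}$ is a smooth curve without boundary that lies in a vertical strip and avoids $\zeta=1/2$ and the imaginary axis. It has exactly two ends, both asymptotic to $\Re\zeta=(I_0-1)/(2\gamma)$. The orbit entering from $\Im\zeta=-\infty$ must therefore leave through $\Im\zeta=+\infty$.

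The change of $\arg w$ is the integral of $-\gamma\Re q$, which is continuous in $I_0$. As $I_0\downarrow1$, the incoming part converges to the orbit on the imaginary axis that tends to $-i\sqrt3/2$. So the time spent near the equilibria diverges. The rest of the integral stays bounded, because $q=O(|\zeta|^{-2})$ and regular level curves have locally bounded length. Hence the change of $\arg w$ tends to $+\infty$.
\end{proof}

\subsection{Billiards among vortices}

Let $z=(z_1,\dots,z_N)$ be distinct points of $\T^2$. An \emph{edge} $E$ is a segment in $\R^2$, with vector $l\ne0$, from a lift of some $z_i$ to a lift of some $z_j$; we allow $i=j$. It is \emph{free} if it contains no further lift. Its force $F^E\in(\R^2)^N$ is defined by
\begin{equation}\label{e:force}
F^E\cdot\xi=\frac{\Gamma^2}{2\pi}\,\frac{(\xi_j-\xi_i)\cdot l}{|l|^2}\qquad\text{for }\xi\in(\R^2)^N .
\end{equation}

\begin{lemma}\label{l:bill}
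Let $z(t)$, $t\in[0,T]$, be a collision-free solution of
\begin{equation}\label{e:forced}
\dot z_i=\gamma\sum_{j\ne i}K(z_i-z_j)+\gamma^{-1}\big(F_i^{E(t)}\big)^\perp .
\end{equation}
Assume that the pair of lifts defining $E(t)$ is piecewise constant, and that the edge is free on the closure of each interval of constancy. Then $z$ is a uniform limit of the first $N$ components of collision-free solutions of \eqref{e:pv} with circulations $\gamma,\dots,\gamma,\Gamma,-\Gamma$, for which $z_+-z_-\to0$ uniformly.
\end{lemma}

\begin{proof}
Initially $|w|=\delta$. We take $L$ large and then $\delta$ small. Constants may depend on the reference solution of \eqref{e:forced}, but not on $L$ or $\delta$. An \emph{impact} on $z_j$ is the part of a motion between the sections $\Im\zeta=-L$ and $\Im\zeta=L$, where $\zeta=(z_j-m)/w$, when it starts on one of the orbits of Lemma~\ref{l:scat}. A \emph{flight} is the motion between two impacts.

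\medskip
{\sc Step 1. Flights and impacts.} If the distance $r$ from $m$ to the nearest $z_i$ is at least $L|w|/2$, then
\begin{equation}\label{e:flight}
\dot m=-\frac{i\Gamma w}{2\pi|w|^2}+O(1/r),\qquad\dot w=O(|w|/r^2),
\end{equation}
and the dipole induces a velocity $O(|w|/r^2)$ on the other vortices. Conservation of the energy of \eqref{e:pv} gives
\begin{equation}\label{e:size}
|w|=\delta\,g(z)\,(1+O(1/L)),
\end{equation}
with $g$ a smooth positive function of the first $N$ positions. Consider a flight along a free edge. Integrating \eqref{e:flight} shows that $w$ changes by $O(\delta/L)$, and that the dipole displaces the other vortices by $O(\delta/L)$. The flight lasts $(1+O(1/L))\,2\pi|l||w|/\Gamma$.

An impact lasts a time at most $C_L\delta^2$. After rescaling by $|w|$ it converges, as $\delta\to0$, to the planar motion of Lemma~\ref{l:scat}. In particular $\Gamma w+\gamma z_j$ changes by $o(\delta)$.

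\medskip
{\sc Step 2. The effect of an itinerary.} Suppose that the dipole makes a round trip along a free edge from $z_i$ to $z_j$. At $z_j$ the vector $w$ changes from $i|w|l/|l|$ to its opposite, up to $O(\delta/L)$. Hence $\gamma z_j$ increases by $2i\Gamma|w|l/|l|$, and $\gamma z_i$ decreases by the same amount, with the same error. Dividing by the duration of the trip, we recover the last term of \eqref{e:forced} up to $O(1/L)$.

Let $\varsigma$ be $\delta$ times the number of round trips. By \eqref{e:size}, the pair $(t,z)$ follows, up to $O(1/L)$, the Euler scheme of step $\delta$ for \eqref{e:forced} rewritten with $dt/d\varsigma=4\pi|l|g(z)/\Gamma$. We read off from the reference solution the number of round trips to be made on each edge, continuing slightly beyond time $T$. We join consecutive edges by finite chains of free edges; these transfers change $(t,z)$ by $O(\delta)$. This fixes a finite itinerary. By Gronwall's lemma, a motion stays within $C/L$ of the reference solution for as long as it follows the itinerary.

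\medskip
{\sc Step 3. The itinerary is realized.} Let $z_i$ be the first vortex of the itinerary. Start from the data $z(0)$, $w=\delta e^{i\alpha}$, $m=z_i-iLw$, with $\alpha\in[0,6\pi]$. Suppose inductively that for $\alpha$ in a compact interval the dipole follows the itinerary up to the exit section of some vortex, that the exit time is continuous in $\alpha$, and that the exit direction covers an angle of at least $6\pi$.

Fix a small angle $\alpha_0$, independent of $L$ and $\delta$, such that the cone of opening $2\alpha_0$ around each edge of the itinerary, cut just beyond its endpoint, stays away from the other vortices. Restrict to a subinterval on which the angle between the exit direction and the next edge has range exactly $[-\alpha_0,\alpha_0]$. For these data the dipole flies almost straight until it reaches the section $\Im\zeta=-L$ of the next vortex. In the second half of the flight \eqref{e:flight} gives
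$$\dot\zeta=\frac{i\Gamma}{2\pi|w|^2}\big(1+O(1/L)\big),$$
so the crossing is transversal and depends continuously on $\alpha$. For the two extreme angles, $\Re\zeta$ at the crossing has opposite signs and modulus at least $c/\delta$. We can therefore restrict to a subinterval on which $\zeta$ sweeps exactly the orbits of Lemma~\ref{l:scat}. On this subinterval the next impact takes place, and the exit direction again covers an angle of at least $6\pi$. After finitely many steps we obtain the required motion.
\end{proof}

\subsection{Proof of Theorem~\ref{t:approx}}

{\sc Step 1. Discretization.} Set $\rho=\curl b+M>0$ and $f=-\div\sigma$. The curl of \eqref{e:reyn} reads $\partial_t\rho+\div(\rho b+f^\perp)=0$, with $\rho(0)=M$. Let $z_1(t),\dots,z_N(t)$ be the images of a square grid under the flow of $b+f^\perp/\rho$, and let $\gamma=M/N$. These points are $cN^{-1/2}$-separated, so the Riemann sums for $K*\rho=b$ converge uniformly as $N\to\infty$. Thus
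\begin{equation}\label{e:target}
\dot z_i=\gamma\sum_{j\ne i}K(z_i-z_j)+\gamma^{-1}F_i^\perp,\qquad F_i=\gamma\big((f/\rho)(t,z_i)+o(1)\big).
\end{equation}
Since $\int f=0$, a common translation of the points with velocity $o(1)$ ensures that $\sum_iF_i=0$.

\medskip
{\sc Step 2. The forces can be carried by edges.} We claim that for large $N$ and all $t$, the vector $F(t)$ is an interior point of the convex hull of the $F^E$, in the space of vectors with zero sum.

Otherwise, along a sequence $N\to\infty$, $t_N\to t$, there are nonconstant $\xi\in(\R^2)^N$ with $F^E\cdot\xi\le F\cdot\xi$ for all edges. For each $i,j$ there is an edge with $|l|\le3$ and $(\xi_j-\xi_i)\cdot l\ge|\xi_j-\xi_i|$. So $F\cdot\xi>0$, and we may normalize $F\cdot\xi=\Gamma^2/(2\pi)$ and $\sum_i\xi_i=0$. Then $(\xi_j-\xi_i)\cdot l\le|l|^2$ for every edge, and in particular $|\xi_i|\le9$.

Along a subsequence $\gamma\sum_i\xi_i\delta_{z_i}\rightharpoonup\bar\xi\rho(t)$, with $\bar\xi$ bounded and periodic. Testing the inequality against the product measures gives $(\bar\xi(z')-\bar\xi(z))\cdot(z'-z)\le|z'-z|^2$ for almost all $z,z'\in\R^2$. The symmetric gradient of $\bar\xi$ is therefore at most $I$ in the sense of distributions, and
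$$\frac{\Gamma^2}{2\pi}=\int f\cdot\bar\xi=\langle\nabla\bar\xi,\sigma\rangle\le\int\tr\sigma(t).$$
This contradicts the assumption and proves the claim.

\medskip
{\sc Step 3. Conclusion.} By \eqref{e:force}, the force of an edge is a convex combination of the forces of the free edges into which it splits. Hence $F(t)$ is interior to the convex hull of the forces of finitely many free edges. This persists for nearby times, with continuous weights. We split $[0,T]$ into finitely many closed intervals with this property, and on each we alternate rapidly between the edges, in proportion to their weights. The solution of \eqref{e:forced} then converges uniformly to that of \eqref{e:target}, so the edges remain free along it.

We apply Lemma~\ref{l:bill} and then Lemma~\ref{l:mp}. The resulting smooth solutions have $\|\curl v\|_{L^1}\le2M+2\Gamma$. Along a diagonal sequence their vorticities converge weakly to $\rho-M=\curl b$, uniformly in time, and so their velocities converge to $b$ in $C([0,T];L^1)$.\qed

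\section{Mixing, dissipation and loss of compactness}\label{s:end}

From now on $\eta$ is fixed, and $\|\cdot\|$ is the norm of $L^2(\T^2)$.

\begin{propos}\label{p:block}
There are $C_0,c_1,\eps_0>0$ with the following property. For $0<\eps\le\eps_0$ there is a random smooth field $B=\nabla^\perp\psi$ on $[0,2]\times\T^2$, vanishing to infinite order at $t=0$ and $t=2$, such that
\begin{equation}\label{e:block}
\curl B\ge-C_0,\qquad\|\nabla_{t,z}\psi(t)\|\le C_0 .
\end{equation}
Moreover, for every continuous path $g$ with $\sup|g|\le\sqrt\eps$, the flow $X^g$ of $B(t,\cdot+g(t))$ at time $2$ satisfies
\begin{equation}\label{e:gap}
\E\|P_\eps(f\circ X^g)\|^2\le(1-c_1)\|f\|^2\qquad\text{for all $f$ of zero mean.}
\end{equation}
\end{propos}

\begin{proof}
Choose $n$ as in Proposition~\ref{p:sep}. On $[0,1]$ take the spatial mollification of $b_n$ at scale $\tau_n^3/2$, seen in the frame moving with its constant mean. On $[1,2]$ take the shear $\alpha\,e\sin2\pi(e^\perp\cdot z+\alpha')$. Here $\alpha,\alpha'$ are uniform in $[0,1]$ and $e$ is uniform in $\{(1,0),(0,1),(1,1)\}$. Reparametrize time on both intervals by fixed increasing functions that are flat at the endpoints. Finally translate the whole field by a uniformly random vector. All these choices are independent. The bounds \eqref{e:block} follow from \eqref{e:time} and \eqref{e:rho}.

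Let $Z=X^g(z+\eps\xi)-X^g(z)$, with $z$ and $\xi$ as in Proposition~\ref{p:sep}. Thanks to the random translation,
$$\|f\|^2-\E\|P_\eps(f\circ X^g)\|^2=\frac12\sum_{k\ne0}|\hat f(k)|^2\;\E\big|e^{2\pi ik\cdot Z}-1\big|^2 .$$
Since $\sqrt\eps\le\tau_n^3/2$, Proposition~\ref{p:sep} applies on $[0,1]$. With probability at least $c_0$, the difference $Z_1$ at time $1$ is at distance at least $c_0$ from $\Z^2$.

Fix $k\ne0$. At least two of the three vectors $e$ satisfy $|k\cdot e|\ge1$, and any two of them form a basis of $\Z^2$. So for one of these two, $e^\perp\cdot Z_1$ is at distance at least $cc_0$ from $\Z$. For this $e$, for a fixed fraction of the values of $\alpha'$, and for $\eps_0$ small, we get $k\cdot Z=k\cdot Z_1+\alpha\mu$, where $\mu$ is independent of $\alpha$ and $|\mu|\ge cc_0$. Averaging in $\alpha$ bounds the last expectation from below, uniformly in $k$ and $\eps$.
\end{proof}

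\begin{proof}[Proof of Theorem~\ref{t:main}]
We call \emph{block} the reversed field $-B(2-t)$. For $\kappa=0$ it sends the datum $f$ to $f\circ X^0$.

\medskip
{\sc Step 1. Mixing by blocks.} We may assume $\eps\le\eps_0$. We claim that for each $m$ there is a random concatenation of $m$ blocks whose transport operator $S_m$ satisfies
$$\E\|P_\eps S_mf\|^2\le(1-c_1/2)^m\|f\|^2\qquad\text{for all $f$ of zero mean.}$$
Given $S_m$, let $S$ be the operator of an independent block with parameter $\eps'$, and write
$$P_\eps S_mSf=P_\eps S_mP_{\eps'}Sf+P_\eps S_m(I-P_{\eps'})Sf .$$
By \eqref{e:gap}, the first term has mean square norm at most $(1-c_1/2)^m(1-c_1)\|f\|^2$. The operator $P_\eps S_m$ is compact, so the norm of $P_\eps S_m(I-P_{\eps'})$ tends to zero, boundedly, as $\eps'\to0$. The claim follows with $S_{m+1}=S_mS$ and $\eps'$ small. For the given $f$ we select a realization that satisfies the bound.

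\medskip
{\sc Step 2. Dissipation by blocks.} Let $\eps=2\sqrt\kappa$. If $\eps>\eps_0$, the zero field already gives uniform exponential decay. Otherwise apply one block, followed by the zero field for one unit of time. Let $g$ be $\sqrt{2\kappa}$ times a planar Brownian motion. The stochastic representation of \eqref{e:scalar} gives
$$\theta^\kappa(3)=\E_g\,P_\eps\big[f\big(X^g+g(2)\big)\big].$$
With probability at least $1/2$ we have $\sup_{[0,2]}|g|\le\sqrt\eps$. By Jensen's inequality and \eqref{e:gap}, some realization of the block satisfies $\|\theta^\kappa(3)\|^2\le(1-c_1/2)\|f\|^2$. We repeat this $m$ times.

\medskip
{\sc Step 3. Passage to Euler flows.} In both cases we take $m=\lfloor T/3\rfloor$ and extend the field by zero up to time $T$. Its time reversal $b=\nabla^\perp\psi$ is smooth, vanishes at $t=0$, and satisfies \eqref{e:block}. Set
$$V=\nabla^\perp\Delta^{-1}\partial_t\psi,\qquad\sigma_0=b\otimes b+\nabla V+\nabla V^T,\qquad\sigma=\sqrt{1+|\sigma_0|^2}\,I-\sigma_0 .$$
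Then $\sigma\ge0$, equation \eqref{e:reyn} holds, and $\int\tr\sigma$ is bounded in terms of $C_0$ alone. We apply Theorem~\ref{t:approx}, reverse time, and use Lemma~\ref{l:stab}. This proves (i) and (ii) with $\|\curl v\|_{L^1}\le C_2$, for an absolute constant $C_2$. Replacing $v$ by $C_2^{-1}v(t/C_2)$, and rescaling $T$ and $\kappa$ accordingly, completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Fix a continuous $f\ne0$ of zero mean, and $T$ with $2e^{-cT}\le1/2$. Apply Theorem~\ref{t:main}(i) with $\eps=1/j$ and reverse time. The flows $X_j$ of the resulting solutions $v_j$ satisfy $\|P_{1/j}(f\circ X_j(T))\|\le\|f\|/2$. If a subsequence of $X_j(T)$ converged in measure, then $f\circ X_j(T)$ would converge in $L^2$ along it, and the left-hand side would tend to $\|f\|$. This is a contradiction.

Finally, since $K$ is odd, $|\frac{d}{dt}\int\varphi\curl v_j|\le C\|\varphi\|_{C^2}$ for every test function $\varphi$. The vorticities are thus weakly equicontinuous in time, and a subsequence of $v_j$ converges in $C([0,T];L^p)$ for all $p<2$.
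\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} G. Alberti, S. Bianchini, G. Crippa, \emph{A uniqueness result for the continuity equation in two dimensions}, J. Eur. Math. Soc. 16 (2014).

\bibitem{A} L. Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. 158 (2004).

\bibitem{Aref} H. Aref, \emph{Motion of three vortices}, Phys. Fluids 22 (1979).

\bibitem{AV} S. Armstrong, V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).

\bibitem{BXY} A. Blumenthal, J. Xue, L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).

\bibitem{BBC} A. Bohun, F. Bouchut, G. Crippa, \emph{Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy}, Nonlinear Anal. 132 (2016).

\bibitem{BRC} A. Bou-Rabee, W. Cooperman, \emph{Superexponential mixing with shears and rotations}, arXiv:2612.03858.

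\bibitem{BGS} G. Bouchitt\'e, W. Gangbo, P. Seppecher, \emph{Michell trusses and lines of principal action}, Math. Models Methods Appl. Sci. 18 (2008).

\bibitem{BC} F. Bouchut, G. Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. 10 (2013).

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BSW} J. Burczak, L. Sz\'ekelyhidi Jr., B. Wu, \emph{Anomalous dissipation and Euler flows}, arXiv:2310.02934.

\bibitem{CDL} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

\bibitem{De} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).

\bibitem{DW} J. Demmel, E. Wiedemann, \emph{Existence of vortex sheets without distinguished sign}, arXiv:2612.48557.

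\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{DG} J. Dorsz, O. Glass, \emph{Exact controllability of the vortex system by means of a single vortex}, preprint (2022).

\bibitem{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer, I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022).

\bibitem{GM} J. B. Garnett, D. E. Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem{GH} F. W. Gehring, K. Hag, \emph{The ubiquitous quasidisk}, American Mathematical Society, 2012.

\bibitem{ISG} D. Iftimie, T. C. Sideris, P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999).

\bibitem{Li} S. Li, \emph{Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign}, arXiv:2611.39779.

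\bibitem{MP} C. Marchioro, M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. 154 (1993).

\bibitem{N} Q.-H. Nguyen, \emph{Quantitative estimates for regular Lagrangian flows with $BV$ vector fields}, Comm. Pure Appl. Math. 74 (2021).

\end{thebibliography}

\end{document}
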